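\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\co{\colon\thinspace}
\def\ep{\epsilon}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\A{\mathcal{A}}

\title{Large Hofer--Zehnder capacity without Zehnder's torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The known closed symplectic manifolds of infinite Hofer--Zehnder capacity come from Zehnder's irrational flow on a torus and its close relatives. We give two other sources of large capacity. First, on a symplectic sum of four-manifolds along a surface of any genus, with two homologically independent rim tori, almost every symplectic form near the standard one has infinite capacity. The same holds on a product of two surfaces of genus at least two, although there every stable hypersurface has a closed characteristic. Second, Fintushel--Stern knot surgery raises the capacity as much as one likes while preserving the homeomorphism type and the class of the symplectic form. In particular a single integral class on a closed simply connected six-manifold is represented by symplectic forms of arbitrarily large capacity.
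\end{abstract}

\maketitle

\section{Introduction}

Let $(X,\omega)$ be a closed symplectic manifold, and for a smooth function $H\co X\to\R$ define $X_H$ by $\omega(X_H,\cdot)=-dH$. Call $H$ \emph{slow} if $X_H$ has no nonconstant periodic orbit of period at most $1$. The \emph{Hofer--Zehnder capacity} is
\[ c_{HZ}(X,\omega)=\sup\{\max H-\min H\mid H\mbox{ is slow}\}. \]
The slow functions constructed below attain their extreme values on open sets, so our lower bounds also hold for the original definition in \cite{HZ}.

When the capacity is finite, almost every level of every Hamiltonian carries a periodic orbit \cite{HZ}. Lu \cite{Lu} proved finiteness in the presence of a nonzero Gromov--Witten invariant with two point constraints. By work of Li and Liu this covers all symplectic four-manifolds with $b^+=1$ \cite[Theorem 1.2]{U}.

In the other direction, Zehnder \cite{Ze} found linear symplectic forms on $T^{2n}$ that are \emph{aperiodic}: some nonconstant Hamiltonian has no nonconstant periodic orbit at all, so the capacity is infinite. Usher \cite{U} transplanted this behavior into the necks of symplectic sums along tori, and conjectured that every symplectic four-manifold with $b^+>1$ admits an aperiodic form. Beiner \cite{Be} has recently shown that Zehnder's hypersurfaces also force the alternative ECH capacities to be infinite.

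The four-dimensional examples share two features. The first is a stable hypersurface without closed characteristics, which is a circle bundle over $T^2$. (A hypersurface $Y$ in a symplectic four-manifold is \emph{stable} if it has a one-form $\lambda$ with $\lambda\wedge\omega|_Y$ nowhere zero and $d\lambda=f\omega|_Y$ for some function $f$.) The second is that $[\omega]$ is irrational. The introduction to \cite{U} raises the corresponding questions: can the capacity of a closed manifold be infinite for a reason other than aperiodicity, and what happens for rational forms? We show that large capacity depends on neither feature.

Suppose that a symplectic four-manifold $(X,\omega)$ contains a principal circle bundle $p\co Y\to V$ over a closed connected surface, and that $\omega|_Y=p^*\omega_V$ for an area form $\omega_V$. Following \cite{U}, we say that $Y$ is \emph{$\omega_V$-embedded}. The neck of any symplectic sum is of this kind. A \emph{rim torus} is the preimage under $p$ of a simple closed curve.

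\begin{theorem}\label{infinite}
Let $Y\to V$ be $\omega_V$-embedded in a closed symplectic four-manifold $(X,\omega)$, where $V$ has any genus. There is a $C^0$-neighborhood $\mathcal{U}$ of $\omega$ such that $c_{HZ}(X,\omega')=\infty$ for every symplectic form $\omega'\in\mathcal{U}$ that gives some two rim tori rationally independent areas.
\end{theorem}

\begin{cor}\label{sums}
On each of the following closed four-manifolds, every symplectic form close to the standard one has infinite Hofer--Zehnder capacity, except perhaps those whose classes lie in a countable union of hyperplanes of $H^2(X;\R)$.
\begin{itemize}
\item[(i)] Any symplectic sum of $M_+$ and $M_-$ along a connected surface $V$ such that the kernel of $H_1(V;\R)\to H_1(M_+;\R)\oplus H_1(M_-;\R)$ has dimension at least two. This includes all sums of simply connected manifolds along surfaces of positive genus.
\item[(ii)] Any product of two surfaces of positive genus.
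\end{itemize}
\end{cor}

So these manifolds satisfy the consequence of Usher's conjecture that some symplectic form has infinite capacity. The cause cannot in general be a hypersurface of the kind found in \cite{Ze,U}:

\begin{theorem}\label{stable}
Let $X$ be a product of two closed surfaces of genus at least two, with any symplectic form. Then every closed stable hypersurface in $X$ has a closed characteristic. Hence there are closed symplectic manifolds of infinite Hofer--Zehnder capacity in which all stable hypersurfaces have closed characteristics.
\end{theorem}

Our second construction does not perturb the cohomology class, so it applies to rational forms.

\begin{theorem}\label{rational}
Let $(X,\omega)$ be a closed simply connected symplectic four-manifold containing a symplectic torus $F$ of square zero with simply connected complement, for instance an elliptic surface $E(n)$, $n\geq1$, with an integral K\"ahler form.
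\begin{itemize}
\item[(i)] There is $c>0$ with the following property. If $K$ is a connected sum of $g$ nontrivial fibered knots, then the knot surgery manifold $X_K$ of \cite{FS} has a symplectic form $\omega_K$ with
\[ c_{HZ}(X_K,\omega_K)\geq c\,g^{1/20}, \]
and some homeomorphism $X_K\to X$ identifies $[\omega_K]$ with $[\omega]$.
\item[(ii)] For every $k\geq1$, the class of the product form on the smooth manifold $X\times\mathbb{C}P^k$ is represented by symplectic forms of arbitrarily large Hofer--Zehnder capacity.
\end{itemize}
\end{theorem}

\begin{theorem}\label{products}
Let $M$ be a closed connected symplectic manifold of positive dimension, fix $a>0$, and let $\Sigma_g$ be the closed surface of genus $g$ and area $a$. Then $c_{HZ}(M\times\Sigma_g)\to\infty$ as $g\to\infty$.
\end{theorem}

The manifolds $E(1)_K$ and $S^2\times\Sigma_g$ have $b^+=1$, so in these cases the capacities are finite and unbounded. For example, a product of two surfaces of area one is an integral K\"ahler surface of volume one whose factors each have capacity one \cite{Si}, and yet its capacity can be as large as we please.

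These results stop short of the two questions above. We do not prove that the forms in Theorem \ref{stable} fail to be aperiodic, since we say nothing about hypersurfaces that are not stable. Nor do we decide whether a single rational form can have infinite capacity, which is unknown even for the standard $T^4$ \cite{Gi}. Theorem \ref{rational} does show that if rational forms always have finite capacity, then no bound can depend only on the smooth manifold and the class of the form.

\subsection{Summary of the constructions}
A perturbation of $\omega$ turns a Lagrangian rim torus into a symplectic torus of some area $\ep$. Near it one sees a charged particle on a flat torus in a magnetic field of strength $\ep$, a system whose capacity is of order $1/\ep$ (compare \cite{Bi}). If the areas of the rim tori are incommensurable, then for one fixed form $\ep$ takes arbitrarily small values, and the point is that the corresponding tori have neighborhoods of uniform size. Irrational classes are exploited in a related way in the work of Entov and Verbitsky on packings \cite{EV}.

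The second construction combines two ideas. Abbondandolo, Bramham, Hryniewicz and Salom\~ao \cite{ABHS} removed most of the volume of a contact form without creating short orbits, by twisting inside cells that are cyclically permuted by a small rotation; see \cite{Sa} for higher dimensions. We adapt this to obtain a symplectic form of small volume on the product of a closed manifold $M$ with an annulus, with a slow function of large oscillation. The holonomy around the outer boundary is a complicated Hamiltonian diffeomorphism of $M$, and it has to be filled in without spending volume.

This is done with handles, each of which absorbs one Poisson bracket. The principle goes back to Banyaga's perfectness theorem \cite{Ba} and to the relation between commutators and Hamiltonian fibrations over surfaces \cite{En}. It has been applied to packing problems by Edtmair \cite{Ed} and, with a single handle, in \cite{OA}. We use an elementary infinitesimal version in which each handle is needed only over a small ball in $M$. The handles may therefore be twisted, and this is what allows knot surgery and keeps the homology fixed.

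\subsection{Outline of the paper}
Section \ref{pert} proves Theorem \ref{infinite}. Section \ref{handles} describes how handles are attached along a submanifold of codimension two, and Section \ref{deform} shows that attaching many of them makes the capacity large. Section \ref{ex} deduces the remaining statements. Throughout, $S^1=\R/\Z$.

\section{Perturbing to a form of infinite capacity}\label{pert}

\begin{lemma}\label{model}
Let $\sigma$ be an area form of finite area on $T^2\setminus\{0\}$, let $\ell$ be a constant-coefficient one-form on $T^2$ whose two periods are rationally independent, and let $\delta>0$. Then
\[ \big((T^2\setminus\{0\})\times(-\delta,\delta)\times S^1,\ \sigma+ds\wedge d\theta+\ell\wedge d\theta\big) \]
has compactly supported slow functions of arbitrarily large oscillation.
\end{lemma}

\begin{proof}
Let $a$ be the area of $\sigma$, and put $r=\frac12\min(a,\delta)$. By the Euclidean algorithm there are linear coordinates $(x,y)\in S^1\times S^1$ on $T^2$ in which $\ell=\ep\,dx+\ep'dy$, with $\ep$ and $\ep'$ nonzero and as small as we like. Assume $|\ep|+|\ep'|<\delta/2$.

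The annulus $\{0<y<1\}$ misses the origin and has area $a$. Changing the sign of $x$ if necessary, write $\sigma=\rho\,dy\wedge dx$ there with $\rho>0$. Let $\bar\rho(y)=\int_0^1\rho(x,y)\,dx$, and define
\[ dp=\bar\rho(y)\,dy,\qquad q=\frac{1}{\bar\rho(y)}\int_0^x\rho(x',y)\,dx'. \]
With a suitable constant of integration, $(p,q)\in(-a/2,a/2)\times S^1$ are coordinates on the annulus with $\sigma=dp\wedge dq$. Moreover $x-q$ is a real-valued function bounded by $1$. Set $s'=s+\ep(x-q)+\ep'y$, so that $|s'-s|<\delta/2$. Our manifold then contains the whole region $\{p^2+s'^2<r^2\}$, and on it the form is
\[ dp\wedge dq+ds'\wedge d\theta+\ep\,dq\wedge d\theta. \]

Let $H=\zeta(p^2+s'^2)$, where $\zeta$ is nonincreasing, is constant near $0$, and vanishes near $r^2$. Hamilton's equations are
\[ \dot q=2\zeta'p,\qquad\dot\theta=2\zeta's',\qquad\dot p=2\ep\zeta's',\qquad\dot s'=-2\ep\zeta'p. \]
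Along a nonconstant orbit, $(p,s')$ therefore moves around a circle with minimal period $\pi/|\ep\zeta'|$. So $H$ is slow if $|\zeta'|<\pi/|\ep|$, which allows any oscillation less than $\pi r^2/|\ep|$. Since $r$ is independent of $\ep$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{infinite}]
First fix a once-holed torus $S\subset V$ and an open regular neighborhood $S'$ of it. Trivialize $Y$ over $S'$. By the coisotropic neighborhood theorem, $X$ contains $S'\times(-2\delta,2\delta)\times S^1$ with the form $\omega_V+ds\wedge d\theta$, for some $\delta>0$. Choose a smooth map $\phi\co S'\to T^2$ that takes the interior of $S$ diffeomorphically to $T^2\setminus\{0\}$ and everything else to $0$.

Every degree-two class on $S'\times(-2\delta,2\delta)\times S^1$ is represented by $\phi^*\ell\wedge d\theta$ for a unique constant-coefficient form $\ell$. After subtracting the differential of a cut-off primitive, we may thus represent each $e\in H^2(X;\R)$ by a closed form $\eta_e$ that equals $\phi^*\ell_e\wedge d\theta$ on $S\times(-\delta,\delta)\times S^1$. Doing this on a basis makes $\eta_e$ linear in $e$.

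If $\omega'$ is a symplectic form $C^0$-close to $\omega$, then $e=[\omega'-\omega]$ is small. The segment from $\omega'$ to $\omega+\eta_e$ then consists of cohomologous symplectic forms, so its ends are symplectomorphic by Moser's theorem. The periods of $\ell_e$ are the $\omega'$-areas of the rim tori over a basis of $H_1(S;\Z)$. If these are rationally independent, Lemma \ref{model} gives $c_{HZ}(X,\omega')=\infty$.

It remains to see that finitely many choices of $S$ suffice. The $\omega'$-areas of the rim tori define a homomorphism $H_1(V;\Z)\to\R$, whose image has rank at least two by hypothesis. Fix a symplectic basis of $H_1(V;\Z)$. Some two of its members $b,b'$ have rationally independent images. Let $b^*$ be the member dual to $b$. Either $b$ and $b^*$ have independent images, or else $b'\neq b^*$ and $b$ and $b^*+b'$ do. In both cases the pair has intersection number $\pm1$, so it is a basis for the homology of a once-holed torus in $V$. Only finitely many pairs arise, and we let $\mathcal{U}$ be the intersection of the corresponding neighborhoods.
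\end{proof}

\section{Attaching handles}\label{handles}

Let $(M,\omega_M)$ be a closed connected symplectic manifold of dimension $2m\geq2$, with universal cover $\tilde M$. Suppose that a closed symplectic $(2m+2)$-manifold $X$ contains $M\times D$ with the product form, where $D$ is a closed disc of area $A$.

\begin{definition}\label{attach}
Remove from the interior of $D$ a collection of $g$ disjoint discs of area $A/2g$, leaving a planar surface $P$. In their place glue compact connected surfaces $S_1,\ldots,S_g$, the \emph{handles}, each with positive genus, one boundary component, and area $A/2g$. Call the result $(\Sigma,\sigma)$. Let $\pi_1(M)$ act on $\Sigma$ by area-preserving diffeomorphisms supported in the interiors of the handles, and put
\[ N=(\tilde M\times\Sigma)/\pi_1(M), \]
with the form induced by $\omega_M+\sigma$. Replacing $M\times D$ by $N$ gives a closed symplectic manifold $(X',\omega')$, which we say is obtained from $X$ by \emph{attaching $g$ handles}.
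\end{definition}

Note that $X'$ and $X$ have the same volume. The goal of this section and the next is the following.

\begin{theorem}\label{general}
For every $T\geq1$ there is $g_0$, depending only on $(M,\omega_M)$, $A$ and $T$, such that $c_{HZ}(X',\omega')\geq T/2$ whenever $g\geq g_0$. If $M$ is a two-torus one can take $g_0=O(T^{20})$.
\end{theorem}

From now on $C$ denotes a constant, varying from line to line, that depends only on $(M,\omega_M)$ and $A$. We write $\bar k$ for the mean value of a function $k$ on $M$, and $\{u,v\}=\omega_M(X_u,X_v)=dv(X_u)$. For functions on $M\times\Sigma$, brackets and Hamiltonian vector fields are taken along $M$.

We will deform $\omega'$ by the differentials of one-forms that are locally finite sums $\A=\sum_af_a\theta_a$, where the $\theta_a$ are one-forms on $\Sigma$ and the $f_a$ are functions on $M\times\Sigma$. The following is the usual curvature formula for a Hamiltonian connection.

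\begin{lemma}\label{curv}
The form $\omega_M+\sigma+d\A$ is nondegenerate wherever
\[ R=\sigma+d_\Sigma\A-\sum_{a<b}\{f_a,f_b\}\,\theta_a\wedge\theta_b \]
is a positive multiple of $\sigma$. Here $d_\Sigma$ is the differential in the directions of $\Sigma$.
\end{lemma}

\begin{proof}
In coordinates on $\Sigma$ write $\A=u\,dx+v\,dy$. The sum in $R$ is then $\{u,v\}dx\wedge dy$. Since $m\,d_Mu\wedge d_Mv\wedge\omega_M^{m-1}=\{u,v\}\omega_M^m$, expanding gives $(\omega_M+\sigma+d\A)^{m+1}=(m+1)\,\omega_M^m\wedge R$.
\end{proof}

\begin{lemma}\label{brackets}
There are open balls $U_1,\ldots,U_J\subset M$, functions $v_j\in C_c^\infty(U_j)$, and linear maps $L_j\co C^\infty(M)\to C_c^\infty(U_j)$ such that, for all $k$,
\[ \sum_{j=1}^J\{L_jk,v_j\}=\bar k-k,\qquad\|L_jk\|_{C^2}\leq C\|k\|_{C^2}. \]
\end{lemma}

\begin{proof}
Use a metric compatible with $\omega_M$, and let $W$ be the gradient vector field with $\operatorname{div}W=k-\bar k$. The Schauder estimates give $\|W\|_{C^2}\leq C\|k\|_{C^2}$. Take a finite partition of unity subordinate to Darboux balls. Let the $v_j$ be the coordinate functions of these balls, each cut off away from the support of the corresponding member of the partition. (So each ball is listed $2m$ times.) Splitting $W$ by the partition and expanding in coordinates gives $W=\sum_ju_jX_{v_j}$, with $u_j\in C_c^\infty(U_j)$ linear in $W$ and $\|u_j\|_{C^2}\leq C\|W\|_{C^2}$. As $\operatorname{div}(uX_v)=-\{u,v\}$, we may take $L_jk=u_j$.
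\end{proof}

Fix $\kappa\in C_c^\infty((4,5))$ with $0\leq\kappa\leq2$ and $\int\kappa=1$. Fix also a nonnegative $r\in C_c^\infty((-1,1))$ whose integer translates sum to $1$, so that $\int r=1$. For large $n$, the functions $r_i(t)=r(nt-i)$, $i\in\Z/n$, form a partition of unity on $S^1$.

\begin{lemma}\label{forms}
There is $a_0>0$, depending only on $J$ and $A$, for which the following holds whenever $n=\lfloor g/J\rfloor\geq C$. There is an annulus $E=[0,5]\times S^1$ in the interior of $P$, with coordinates $(s,t)$, such that $\{s=0\}$ bounds a disc in $P$ lying outside $E$. There are distinct handles $S_{ij}$ and one-forms $\alpha_{ij},\beta_{ij},\gamma_{ij}$ on $\Sigma$, for $i\in\Z/n$ and $1\leq j\leq J$. These satisfy:
\begin{itemize}
\item[(a)] $\sigma\geq a_0\,ds\wedge dt$ on $E$.
\item[(b)] The forms $\alpha_{ij}$ and $\beta_{ij}$ are closed and supported in the interior of $S_{ij}$. The form $\gamma_{ij}$ is supported in $P\cup S_{ij}$, away from $\partial\Sigma$ and the other handles, and vanishes on $[0,4]\times S^1$. Moreover
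\[ d\gamma_{ij}=\alpha_{ij}\wedge\beta_{ij}-n\kappa(s)r_i(t)\,ds\wedge dt. \]
\item[(c)] At most $C$ of these forms are nonzero at any point. The wedge product of any two of them is bounded in absolute value by $Cn\sigma$, and $|dt\wedge\gamma_{ij}|\leq C\sigma$ on $E$.
\end{itemize}
\end{lemma}

\begin{proof}
Start with the strip $[0,8]\times\R$, with coordinates $(s,x)$. Replace $J$ disjoint discs in $(6,7)\times(0,1)$ by once-holed tori $S_{0j}$, and their translates by $i\in\Z$ by copies $S_{ij}$. This gives a surface $Z$ with an action of $\Z$. Fix an invariant area form $\mu$ on $Z$ that equals $ds\wedge dx$ outside the $S_{ij}$.

Choose closed forms $\alpha_{0j},\beta_{0j}$ supported in the interior of $S_{0j}$ with $\int\alpha_{0j}\wedge\beta_{0j}=1$, and with supports missing a closed disc $\Delta_j$ in that interior. Delete from $\{4<s<7\}\subset Z$ the disc $\Delta_j$ and all the handles other than $S_{0j}$. On the resulting connected open surface,
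\[ \alpha_{0j}\wedge\beta_{0j}-\kappa(s)r(x)\,ds\wedge dx \]
has compact support and integral zero. It therefore has a compactly supported primitive $\gamma_{0j}$. Define the other forms by translation. None of these choices depends on $n$.

Now pass to $Z/n\Z$, with $n$ large enough that each support embeds, and put $t=x/n$. Cap off $\{s=0\}$ with a disc. Raise the genus of each $S_{ij}$ as needed inside the translate of $\Delta_j$, and place the $g-nJ$ remaining handles in $\{7<s<8\}$. We obtain a surface diffeomorphic to $\Sigma$, with handles corresponding to handles, on which (b) holds.

Let $Q$ be the part $\{0\leq s\leq7\}$ of this surface with the interiors of the translates of the $\Delta_j$ removed. For $a_0>0$, the form $(a_0/n)\mu$ gives the planar part of $Q$ area at most $7a_0$, and gives the part of $Q$ in each handle area at most $Ca_0/n$. Because $g<2nJ$, we can fix $a_0$ so small that these are less than $A/2$ and $A/2g$ respectively. Hence there is an area form $\sigma'$ that is at least $(a_0/n)\mu$ on $Q$ and gives $P$ and each handle the same area as $\sigma$ does.

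The difference $\sigma-\sigma'$ has a primitive whose pullback to each component of $\partial P$ vanishes, so Moser's argument identifies the two forms by a diffeomorphism preserving each piece. We may therefore assume that $\mu\leq(n/a_0)\sigma$ on $Q$. Since $ds\wedge dt=\mu/n$ on $E$, this gives (a). By periodicity the supports overlap boundedly, and the wedge products of our forms with each other and with $dx=n\,dt$ are bounded by $C\mu$. This gives (c).
\end{proof}

\section{The main deformation}\label{deform}

The next proposition says that many handles can absorb any Hamiltonian of small mean value.

\begin{prop}\label{absorb}
Let $h\co M\times[0,4]\times S^1\to\R$ be smooth, zero near $s=0$, and equal near $s=4$ to a function $k\co M\times S^1\to\R$. Write $k_t=k(\cdot,t)$ and $\Lambda=1+\|k\|_{C^2}$. Suppose that
\[ \partial_sh\geq-a_0/8\qquad\mbox{and}\qquad\bar k_t\leq a_0/8\mbox{ for all }t. \]
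If $g\geq C\Lambda^4$, then $\omega'$ is symplectomorphic to a form on $X'$ that equals $\omega_M+\sigma+d(h\,dt)$ on $M\times[0,4]\times S^1\subset M\times E$.
\end{prop}

\begin{proof}
Extend $h$ over $4\leq s\leq5$ by $h=(1-\int_4^s\kappa)k$, so that $h\,dt$ extends by zero to $X'$. Put $u_{ij}=L_jk_{i/n}$ and $w_{ij}=\{u_{ij},v_j\}$. For $0\leq\tau\leq1$ define
\[ \A_\tau=\tau^2h\,dt+\frac{\tau}{\sqrt n}\sum_{i,j}(u_{ij}\alpha_{ij}+v_j\beta_{ij})+\frac{\tau^2}{n}\sum_{i,j}w_{ij}\gamma_{ij}. \]

We first check that this is a one-form on $X'$. The coefficients of the terms with index $(i,j)$ are supported in the ball $U_j$. A lift of $U_j$ to $\tilde M$ identifies the part of $N$ over $U_j$ with $U_j\times\Sigma$, and we use it to define these terms. All such identifications agree near $P$. Inside $S_{ij}$, only the terms with index $(i,j)$ are nonzero. So $\A_\tau$ is well defined and supported in the interior of $N$, and near each point Lemma \ref{curv} applies to the formula as written.

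By Lemma \ref{forms}(b), $d_\Sigma\A_\tau$ contains the terms $\tau^2n^{-1}w_{ij}\alpha_{ij}\wedge\beta_{ij}$. In $R$ these cancel exactly against the brackets of $u_{ij}\alpha_{ij}$ with $v_j\beta_{ij}$. What remains is
\[ R=\sigma+\tau^2B\,ds\wedge dt+R',\qquad B=\partial_sh-\kappa\sum_ir_i\sum_jw_{ij}, \]
where $B$ is supported in $M\times E$ and $R'$ collects the brackets involving some $\gamma_{ij}$.

For $s\leq4$ we have $B=\partial_sh\geq-a_0/8$. For $s\geq4$, Lemma \ref{brackets} gives
\[ B=-\kappa\sum_ir_i\big(\bar k_{i/n}+k_t-k_{i/n}\big)\geq-\frac{a_0}{4}-\frac{2\Lambda}{n}, \]
since $|t-i/n|\leq1/n$ on the support of $r_i$.

The functions $h,u_{ij},v_j,w_{ij}$ that enter $R'$ have first derivatives along $M$ bounded by $C\Lambda$. (For $h$, recall that the $\gamma_{ij}$ vanish where $s\leq4$.) Their brackets are thus bounded by $C\Lambda^2$. By Lemma \ref{forms}(c), the terms of $R'$ of types $dt\wedge\gamma$ and $\gamma\wedge\gamma$ contribute at most $C\Lambda^2n^{-1}\sigma$. Those of types $\alpha\wedge\gamma$ and $\beta\wedge\gamma$ contribute at most $C\Lambda^2n^{-1/2}\sigma$. Together with Lemma \ref{forms}(a) this yields
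\[ R\geq\left(\tfrac34-C\Lambda^2n^{-1/2}\right)\sigma, \]
which is positive when $g$ is at least a sufficiently large multiple of $\Lambda^4$. The forms $\omega'+d\A_\tau$ are then symplectic for all $\tau\in[0,1]$, and Moser's theorem identifies $\omega'$ with $\omega'+d\A_1$.
\end{proof}

We will build $h$ from the following variant of the construction in \cite{ABHS}.

\begin{lemma}\label{cells}
Given $T\geq1$ and $0<\ep\leq1$, there are an integer $\nu\geq T/\ep$, disjoint open sets $O_l\subset M$ for $l\in\Z/\nu$, and smooth functions $G,f\co M\to\R$ such that:
\begin{itemize}
\item[(a)] $|G|\leq\ep$, and the time-one map of $X_G$ sends each $O_l$ onto $O_{l+1}$;
\item[(b)] $f\geq0$, $\bar f\leq\ep$, and $f=T$ outside a compact subset of $O=\bigcup_lO_l$.
\end{itemize}
If $M$ is a two-torus and $\ep$ is fixed, we can arrange that $\|G\|_{C^2}+\|f\|_{C^2}=O(T^5)$.
\end{lemma}

\begin{proof}
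Choose finitely many disjoint closed Darboux balls that fill all but a fraction $\ep/2T$ of the volume of $M$. Let $G_0$ be a smooth function that equals $\pi|z_1|^2$ in the standard complex coordinates of each ball. Put $G=G_0/\nu$, where $\nu\geq\max(T,\max|G_0|)/\ep$. On each ball the time-one map of $X_G$ multiplies $z_1$ by $e^{2\pi\sqrt{-1}/\nu}$. Let $O_l$ be the union, over the interiors of all the balls, of the sectors $2\pi l/\nu<\arg z_1<2\pi(l+1)/\nu$. Then $O$ has full measure in the balls. So we can take $f=T(1-\psi)$, where $\psi\co O\to[0,1]$ is compactly supported and equals $1$ on a large enough set.

Now suppose $M=S^1\times S^1$ with $\omega_M=a\,dp\wedge dq$, and let $\delta=\ep/8T$ and $\nu=\lceil\max(T,a)/\ep\rceil$. This time take
\[ O_l=\{\delta<p<1-\delta,\ l/\nu<q<(l+1)/\nu\}, \]
\[ G=ap\,\chi(p)/\nu,\qquad f=T\big(1-\psi(p)\psi(\nu q)\big). \]
Here $\chi,\psi\co S^1\to[0,1]$ are standard cutoffs at scale $\delta$. The function $\chi$ is supported in $(0,1)$ and equals $1$ on $[\delta,1-\delta]$, while $\psi$ is supported in $(\delta,1-\delta)$ and equals $1$ on $[2\delta,1-2\delta]$. Then $\bar f\leq8\delta T=\ep$, and both $C^2$ norms are $O(T\nu^2\delta^{-2})=O(T^5)$.
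\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Apply Lemma \ref{cells} with $\ep=\min(1,a_0/48)$. Choose $b_0,b_1\co S^1\to[0,3]$ of integral one, supported in $(0,\frac12)$ and $(\frac12,1)$ respectively. Choose nondecreasing $\chi_0,\chi_1\co[0,4]\to[0,1]$ that vanish near $0$ and equal $1$ near $4$. We require that $\chi_0'\leq2$, that $\chi_0=1$ on $[1,4]$, and that $\chi_1'\geq\frac12$ on $[2,3]$. Set
\[ h=-\chi_0(s)b_0(t)G+\chi_1(s)b_1(t)f. \]
Because $f\geq0$ we have $\partial_sh\geq-6\ep$, and also $\bar k_t\leq3\ep$. So Proposition \ref{absorb} applies once $g\geq g_0=C\Lambda^4$. For a two-torus, $g_0=O(T^{20})$.

We may therefore assume that on $M\times[2,3]\times S^1$ the symplectic form is $\omega_M+\rho\,ds\wedge dt+dh\wedge dt$, where $\rho\geq a_0\geq\ep$. Contracting it with $\partial_t-X_h$ gives $-(\rho+\partial_sh)ds$. The Hamiltonian vector field of the function $s$ is thus
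\[ \frac{\partial_t+b_0(t)X_G-\chi_1(s)b_1(t)X_f}{\rho+\chi_1'(s)b_1(t)f}. \]
A periodic orbit winds some number $d\geq1$ of times in the $t$ direction, and its period is
\[ \int_0^d\big(\rho+\chi_1'(s)b_1(t)f\big)\,dt. \]

During the first half of each turn the orbit undergoes the time-one map of $X_G$, and during the second half it follows a multiple of $X_f$. The flow of $X_f$ preserves each $O_l$ and fixes $M\setminus O$ pointwise. Suppose the orbit lies in $O$ at $t=0$. Each turn then moves it from one $O_l$ to the next, so $\nu$ divides $d$, and the period is at least $\nu\ep\geq T$. Otherwise the orbit lies outside $O$ for $\frac12\leq t\leq1$. There $f=T$, so the period is at least $T/2$.

It follows that $\zeta(s)$ is slow whenever $\zeta'$ is supported in $(2,3)$ and $0\leq\zeta'<T/2$. The hypersurfaces $\{s=\mathrm{const}\}$ separate $X'$, since they bound products of $M$ with discs in $P$. So $\zeta(s)$ extends by constants to a slow function on $X'$, and its oscillation can be arbitrarily close to $T/2$.
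\end{proof}

\section{Examples}\label{ex}

\subsection{Symplectic sums}
We prove Corollary \ref{sums}. If two rim tori are linearly independent in $H_2(X;\R)$, then the classes giving them rationally dependent areas form a countable union of hyperplanes. By Theorem \ref{infinite} it is enough to find two such tori.

Let $\iota\co Y\to X$ be the inclusion and let $p_!$ denote integration along the fibers of $p$. A class $e\in H^2(X;\R)$ evaluates on the rim torus over a curve $c$ as $\pm\langle p_!\iota^*e,[c]\rangle$. So the rim tori span a subspace whose dimension is the rank of $p_!\circ\iota^*$. For the neck of a sum of $M_+$ and $M_-$, Usher \cite[Corollary 4.2]{U} shows that the image of $p_!\circ\iota^*$ is Poincar\'e dual to the kernel of $H_1(V;\R)\to H_1(M_+;\R)\oplus H_1(M_-;\R)$. This proves (i).

For (ii), take $Y=V\times c'\subset V\times V'$, where $c'$ is a nonseparating simple closed curve. Its rim tori span $H_1(V;\R)\otimes[c']$, which has dimension at least two. \qed

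\subsection{Stable hypersurfaces in products of surfaces}
We prove Theorem \ref{stable}. Suppose that $Y\subset X$ is a closed connected stable hypersurface with no closed characteristic. Let $\lambda$ be a stabilizing form, with $d\lambda=f\omega|_Y$, and let $\xi$ be the characteristic vector field with $\lambda(\xi)=1$. Refining a theorem of Hutchings and Taubes \cite{HT}, Cardona and Rechtman \cite[Theorem 3]{CR} prove that one of the following holds.
\begin{itemize}
\item[(1)] The flow has a global section that is a torus, so that $Y$ is the mapping torus of an area-preserving map $\psi$ of $T^2$ with no periodic points.
\item[(2)] $Y$ is a torus bundle over the circle with hyperbolic monodromy. After cutting along an invariant torus, the flow is orbit equivalent to the suspension of a pseudorotation of the annulus, that is, a map whose rotation set is a single irrational number.
\end{itemize}

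In case (1) the group $\pi_1(Y)$ is solvable, so its image in the fundamental group of either factor of $X$ is cyclic. Since $X$ is aspherical, the inclusion of $Y$ factors up to homotopy through a map $j\co Y\to S^1\times S^1$. In particular all periods of $\omega|_Y$ are commensurable. The section has nonzero area, so $j$ has nonzero degree on it. Hence $H_1(T^2;\R)\to H_1(Y;\R)$ is injective, and $\psi$ acts trivially on homology.

Thus $\psi$ is symplectically isotopic to the identity. The components of its flux are periods of $\omega|_Y$, so they are rational multiples of the area of $T^2$. Some power of $\psi$ is therefore Hamiltonian, and has a fixed point by the Conley--Zehnder theorem \cite{CZ}. This is a contradiction.

In case (2), identify the cut manifold with $T^2\times[0,1]$. The asymptotic cycles of all its invariant measures are multiples of one nonzero vector $v\in H_1(T^2;\R)$. The boundary tori are invariant, so $\lambda$ restricts to closed forms on them, with classes $\lambda_0,\lambda_1\in H^1(T^2;\R)$. Let $\vartheta$ be a nonzero constant-coefficient one-form on $T^2$ that annihilates $v$. The signed measure $f\,\lambda\wedge\omega$ is invariant, so by Stokes's theorem
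\[ \pm\int_{T^2}\vartheta\wedge(\lambda_1-\lambda_0)=\int_{T^2\times[0,1]}\vartheta\wedge d\lambda=\int_{T^2\times[0,1]}\vartheta(\xi)\,f\,\lambda\wedge\omega=0. \]
Hence $\lambda_1(v)=\lambda_0(v)$.

An invariant probability measure on the torus along which we cut gives asymptotic cycles $v_0,v_1\in\R v$ at the two ends. They satisfy $\lambda_0(v_0)=\lambda_1(v_1)=1$, because $\lambda(\xi)=1$. So $v_0=v_1\neq0$, and the map that reglues the ends has eigenvalue $1$ on $H_1(T^2;\R)$. Then $b_1(Y)\geq2$, whereas a hyperbolic torus bundle has $b_1=1$.

This contradiction proves the first assertion of the theorem, and the second follows from Corollary \ref{sums}(ii). \qed

\subsection{Products with a surface of large genus}
Take $X=M\times S^2$, where the sphere has area $a$, and let $D$ be a hemisphere. Attach $g$ handles of genus one, with $\pi_1(M)$ acting trivially. The result is $M\times\Sigma_g$ with the product form, and $\Sigma_g$ has area $a$. So Theorem \ref{products} is a case of Theorem \ref{general}. \qed

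\subsection{Knot surgery}
We prove Theorem \ref{rational}. The torus $F$ has a neighborhood $F\times D$ with the product form. Let $K=K_1\#\cdots\#K_g$, where the $K_i$ are nontrivial fibered knots. Use their fiber surfaces as the handles $S_i$, and represent their monodromies by area-preserving maps $\phi_i$ that are the identity near the boundary. Let one generator of $\pi_1(F)=\Z^2$ act trivially on $\Sigma$, and let the other act by $\phi_i$ on $S_i$.

The surface $\Sigma$ is the boundary connected sum of the $S_i$, so the mapping torus of the second generator is the exterior of $K$. Thus $N$ is the product of a circle with the exterior of $K$, and it is glued in so that the longitude $\partial\Sigma$ goes to $\partial D$. This is the manifold $X_K$ of \cite{FS}, and we let $\omega_K=\omega'$. Theorem \ref{general} gives $c_{HZ}(X_K,\omega_K)\geq cg^{1/20}$ for large $g$. After decreasing $c$ this holds for all $g$, since all the $X_K$ contain one fixed Darboux ball.

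The group $\pi_1(N)$ is normally generated by the image of $\pi_1(\partial N)$, and $X\setminus F$ is simply connected. So $X_K$ is simply connected. Collapsing each handle to a point defines a map $\pi\co X_K\to X$ of degree one that is the identity outside $N$. A knot exterior is a homology circle, so $\pi$ is an isomorphism on homology and identifies the intersection forms.

The class $\pi^*[\omega]-[\omega_K]$ vanishes outside $N$, and $H_2(N;\R)$ is spanned by $[F]$. Hence $\pi^*[\omega]=[\omega_K]+b\,PD[F]$ for some $b\in\R$. The two manifolds have equal volume, $F$ has square zero, and $F$ has positive area. Squaring therefore gives $b=0$. By Freedman's theorem \cite{Fr}, an isometry between the intersection forms of two closed simply connected smooth four-manifolds is induced by a homeomorphism. This proves (i).

Such an isometry is also induced by a smooth $h$-cobordism $W$ \cite{Kr}. We now stabilize as in \cite{IP}. The simply connected $h$-cobordism $W\times\mathbb{C}P^k$ has dimension at least seven, so it is a product. We obtain a diffeomorphism $X\times\mathbb{C}P^k\to X_K\times\mathbb{C}P^k$ under which $\omega_K\oplus\omega_{FS}$ pulls back to a form cohomologous to $\omega\oplus\omega_{FS}$. A slow function on $X_K$ pulls back to a slow function on $X_K\times\mathbb{C}P^k$, so this form has capacity at least $cg^{1/20}$. This proves (ii). \qed

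\begin{remark}
Let $X=E(1)$ with $[\omega]$ integral, and let $K$ be a sum of $g$ trefoils, so that the canonical class of $X_K$ is $(2g-1)PD[F]$. The appendix of \cite{U}, together with Lu's theorem, gives $c_{HZ}(X_K,\omega_K)\leq d\,[\omega]^2$ for every positive integer $d$ with $d^2[\omega]^2\geq4+d(2g-1)\int_F\omega$. These capacities therefore lie between constant multiples of $g^{1/20}$ and of $g$. We have not tried to optimize the lower exponent.
\end{remark}

\end{document}
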